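\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\dv}{\mathrm{div}}

\begin{document}

\title{Well-posedness of nonlinear transport equations\\
by finite-dimensional stochastic perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study transport equations on the $d$-dimensional torus whose velocity depends on the solution or on the noise. A Brownian translation has no effect on their uniqueness, and the transport noises known to restore it for the Euler equations use infinitely many Brownian motions. We prove that $d$ Brownian motions are enough. It suffices to add to the constant fields of the translation an explicit, time-independent and arbitrarily small H\"older perturbation. In particular, for any $p>1$, two Brownian motions make the 2D Euler equations well-posed for vorticity in $L^p$. The same noise dissipates passive scalars at a rate independent of the viscosity. Its characteristics solve a uniformly elliptic equation with $C^\alpha$ coefficients, $\alpha<1$ arbitrary, which has no strong solution. The proof rests on a Lyapunov quadratic form, obtained by applying an It\^o--Tanaka correction to the covariance of the noise.
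\end{abstract}

\section{Introduction}

The nonlinear transport equation on the torus $\TT^d$, $d\ge2$,
\begin{equation}\label{det}
\partial_tu+b\cdot Du=0,\qquad b=Ku,
\end{equation}
where $K$ is a linear operator with divergence-free values, includes the 2D Euler equations in vorticity form, the surface quasi-geostrophic (SQG) equation and the incompressible porous media (IPM) equation. V.~Yudovich \cite{Yu} proved that the Euler equations are well-posed for bounded vorticity. For vorticity in $L^p$, $2<p<\infty$, M.~Vishik \cite{Vi} showed that uniqueness fails in the plane in the presence of a force. For IPM it fails without any force, even for bounded solutions \cite{CFG,IV}.

F.~Flandoli, M.~Gubinelli and E.~Priola \cite{FGP} discovered that the noise $\sum_{i=1}^dD_iu\circ dW^i$ restores uniqueness when $b$ is a given H\"older field with a suitably integrable divergence. They also showed why this does not extend to \eqref{det}, or to fields $b$ depending on $W$: the noise is a translation, and a change of frame removes it \cite[Section 6.2]{FGP}. They left both cases open.

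The progress made since then on \eqref{det} uses noise of Kraichnan type, which attaches independent Brownian motions to infinitely many Fourier modes. L.~Galeati and D.~Luo \cite{GL} obtained uniqueness in law for some modified Euler models. M.~Coghi and M.~Maurelli \cite{CM} proved pathwise uniqueness for the Euler equations with $p>3/2$. Their result was extended to all $p>1$, to SQG-type equations and to wider ranges of parameters in \cite{JL,BGM,BG}, and the torus is treated in \cite{LT}. All these proofs use the statistical homogeneity of the noise, together with the new randomness that it supplies at every scale.

We show here that neither feature is needed. We keep the $d$ Brownian motions of \cite{FGP} and consider
\begin{equation}\label{SPDE}
du+b\cdot Du\,dt+\sum_{i=1}^dh_i(x)\,D_iu\circ dW^i_t=0,\qquad
h_i(x)=1+\eps\sum_{j\ne i}g(x_j),
\end{equation}
where $g$ is a finite sum of Weierstrass functions of exponent $\alpha\in(0,1)$:
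\begin{equation}\label{g}
g(y)=2\sum_{r=n}^{2n-1}r^{-1/2-\alpha}\sum_{s=0}^\infty2^{-\alpha s}\cos(2^sry).
\end{equation}
For $\eps=0$ this is the noise of \cite{FGP}. We prove that there are $n$ and $\eps_0>0$, depending only on $d$ and $\alpha$, such that the following facts hold for every $\eps\in(0,\eps_0]$.

\begin{itemize}
\item[(i)] Let $d=2$, $p>1$ and $\alpha<\min\{1/2,\,1-1/p\}$. For every initial vorticity in $L^p$, the stochastic Euler equations have a global solution which is strong in the probabilistic sense. It is pathwise unique among the solutions that are bounded in $L^p$ and square integrable in $(\omega,t,x)$; the last condition is automatic for $p\ge2$. Analogous results hold for SQG and IPM (Theorem~\ref{main}).

\item[(ii)] If $\alpha<1/2$, the linear equation is well-posed for every bounded, divergence-free, \emph{adapted random} field $b$ (Theorem~\ref{random}).

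\item[(iii)] For every $\alpha<1$ and $b=0$, the energy of mean-zero solutions decays exponentially, uniformly in the viscosity (Theorem~\ref{diss}). The equation of characteristics $dX^i=h_i(X)\,dW^i$ has no strong solution, whatever the starting point (Theorem~\ref{nostrong}).
\end{itemize}

As far as we know, this is the first finite-dimensional transport noise that gives uniqueness for \eqref{det} in classes where the deterministic equation lacks it. Finite-dimensional transport noise was known to prevent the collapse of point vortices \cite{FGP2}, to compensate for an irregular dependence on $x$ in scalar conservation laws \cite{GM}, and to prevent blow-up in viscous equations with high probability \cite{FL}.

Let us describe the mechanism. Two particles $X,X'$ at distance $\ell$ separate through the martingales $\int(h_i(X)-h_i(X'))\,dW^i$, on a time scale $\eps^{-2}\ell^{2-2\alpha}$. The covariance of these martingales depends on the position of the pair and may be degenerate. However, the constant part of $h_i$ moves the pair across a distance $\ell$ in the much shorter time $\ell^2$. The pair therefore feels only the spatial average of the covariance, which is of Kraichnan type. The translation is useless by itself, but it allows $d$ Brownian motions to act as infinitely many.

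Averaging along the path of a non-degenerate diffusion is the purpose of the It\^o--Tanaka trick of \cite{FGP}. There it is applied to the drift. We apply it to the covariance of the noise, which remains deterministic even when the drift is random. The argument has two parts. We first find a Fourier multiplier which is a Lyapunov function for the averaged covariance. We then correct it by solving a Poisson equation in the position of the pair. The lacunarity of \eqref{g} makes all the error terms summable.

Several ideas come from earlier work. Measuring the difference of two solutions in a negative Sobolev norm, and absorbing the nonlinearity in the gain produced by the noise, is the method of \cite{CM}. For homogeneous noise this gain is studied in \cite{GGM,DGP,Ro2}, anomalous dissipation in \cite{Ro1}, and the equation for the energy spectrum appears in \cite{Ga}. Correcting a test function by a Poisson equation is classical in averaging theory \cite{PSV}.

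Statement (iii) connects \cite{FGP} with the theory of Y.~Le Jan and O.~Raimond \cite{LR}, in which particles split. It also concerns a classical question. In dimension one, a diffusion coefficient in $C^{1/2}$ gives pathwise uniqueness \cite{YW}, and M.~Barlow \cite{Ba} gave non-degenerate counterexamples below that exponent. Theorem~\ref{nostrong} shows that for $d\ge2$ no exponent below one is sufficient, even for a time-independent diagonal matrix close to the identity. The closest result we know is that of E.~Hess-Childs and K.~Rowan \cite{HR}, on additive noise and time-dependent drifts of negative H\"older regularity.

Some questions remain. Our nonlinear results need $\alpha<1/2$, whereas for Kraichnan noise larger exponents are treated in \cite{BG}. We do not know whether fewer than $d$ Brownian motions can suffice. The method says nothing about Lipschitz noise coefficients or about the 3D Euler equations.

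\paragraph{Plan.}
Section~\ref{sec:av} treats the averaged generator and Section~\ref{sec:corr} the corrector. Section~\ref{sec:lin} contains the basic estimate and the linear theory. Section~\ref{sec:nl} is devoted to \eqref{det}. Section~\ref{sec:ex} gives positive examples and the negative result on characteristics.

\paragraph{Notations.}
We put $\gamma=2-2\alpha$. The torus $\TT^d=(\RR/2\pi\ZZ)^d$ carries the normalized Lebesgue measure. We write $\langle\cdot,\cdot\rangle$ for the duality pairing, $\|\cdot\|_p$ for the norm of $L^p(\TT^d)$, and
$\|u\|_{H^s}^2=\sum_k(1+|k|)^{2s}|\hat u(k)|^2$.
The operator $\Op(t)$ is the Fourier multiplier with symbol $t$, and $E_m$ is multiplication by $e^{\ii m\cdot x}$. With $\nabla_lt(k)=t(k+l)-t(k)$ we have
\begin{equation}\label{comm}
[E_l,E_m\Op(t)]=-E_{l+m}\Op(\nabla_lt),\qquad [D_j,E_m\Op(t)]=\ii m_jE_m\Op(t).
\end{equation}
Norms of operators are taken on $L^2$ unless otherwise stated.

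We fix $T>0$ and a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),P)$ with a $d$-dimensional Brownian motion $W$. The filtration may be larger than that of $W$. We denote by $\HH$ the space of progressively measurable elements of $L^2(\Omega\times[0,T];L^2)$, with the equivalent norms
\[
N_\lambda(u)^2=\EE\int_0^Te^{-\lambda t}\|u_t\|_2^2\,dt,\qquad\lambda\ge0.
\]

\section{The noise and its averaged generator}\label{sec:av}

Let $\Lambda=\{2^sr:\ s\ge0,\ n\le r<2n\}$. For $\ell=2^sr\in\Lambda$ put $c_\ell=r^{-1/2}\ell^{-\alpha}$, so that $c_\ell^2=2^s\ell^{-1-2\alpha}$. The intervals $[\ell,\ell+2^s)$ form a partition of $[n,\infty)$, and their lengths lie between $\ell/2n$ and $\ell/n$. Put
\[
\Lambda_i=\{\pm\ell e_j:\ \ell\in\Lambda,\ j\ne i\}\subset\ZZ^d,\qquad c_l=c_{|l|},\qquad
g_i(x)=\sum_{l\in\Lambda_i}c_le^{\ii l\cdot x}.
\]
Then $h_i=1+\eps g_i$. For $l,l'\in\Lambda_i$ we have, with constants depending on $n$,
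\begin{equation}\label{gap}
l_i=0,\qquad c_l\le|l|^{-\alpha},\qquad
|l+l'|\ge c\max\{|l|,|l'|\}\quad\text{if }l+l'\ne0.
\end{equation}
Each dyadic shell contains a bounded number of points of $\Lambda_i$. Hence
\begin{equation}\label{psi}
\psi(l,z):=c_l\min\{1,|l|/z\}\quad\text{satisfies}\quad
\sum_{l\in\Lambda_i}\psi(l,z)\le Cz^{-\alpha},\qquad z>0.
\end{equation}
In particular $g_i\in C^\alpha$.

The averaged generator is the jump operator on $\ZZ^d$
\[
Mw(k)=\sum_{i=1}^dk_i^2\sum_{l\in\Lambda_i}c_l^2\,\big(w(k+l)-w(k)\big).
\]
The rate of any jump to or from the origin is zero. We look for a weight of size $|k|^{-\gamma}$ on which $M$ is strictly negative, and begin with a continuous version of the problem. For $|\xi|=1$ and $z\ge0$ let
\[
H_j(\xi,z)=(1-\xi_j^2)\big(|\xi+ze_j|^{-\gamma}+|\xi-ze_j|^{-\gamma}-2\big),
\]
with $H_j=0$ when $\xi_j^2=1$. Since $(1-\xi_j^2)|\xi\pm ze_j|^{-\gamma}\le(1-\xi_j^2)^\alpha$, the function $H_j$ is continuous. By Taylor's formula, $|H_j|\le C\min\{1,z^2\}$.

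\begin{lemma}\label{integral}
For every unit vector $\xi$,
\[
I(\xi):=\sum_{j=1}^d\int_0^\infty H_j(\xi,z)\,z^{-1-2\alpha}dz\le-\frac{1-\alpha}{3}.
\]
\end{lemma}

\begin{proof}
Let $y_j=\xi_j^2$. Expanding the hyperbolic cosine, we find for $t>0$
\begin{align*}
\int_0^\infty\big(e^{-t|\xi+ze_j|^2}+e^{-t|\xi-ze_j|^2}-2e^{-t}\big)\frac{dz}{z^{1+2\alpha}}
&=2e^{-t}\int_0^\infty\big(e^{-tz^2}\cosh(2t\xi_jz)-1\big)\frac{dz}{z^{1+2\alpha}}\\
&=e^{-t}t^\alpha\sum_{m\ge0}\frac{(4ty_j)^m}{(2m)!}\,\Gamma(m-\alpha).
\end{align*}
Now use $|k|^{-\gamma}=\Gamma(1-\alpha)^{-1}\int_0^\infty t^{-\alpha}e^{-t|k|^2}dt$. The term $m=0$ is negative and integrable and the others are nonnegative, so we may integrate term by term. For $y_j<1$ this gives
\[
\int_0^\infty H_j\frac{dz}{z^{1+2\alpha}}=(1-y_j)\Big(-\frac1\alpha+\sum_{m\ge1}\beta_my_j^m\Big),\qquad
\beta_m=\frac{4^m\,m!\,\Gamma(m-\alpha)}{(2m)!\,\Gamma(1-\alpha)}.
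\]
Here $\beta_1=2$, $\beta_2=\frac43(1-\alpha)$ and $\beta_{m+1}/\beta_m=(m-\alpha)/(m+\frac12)<1$. The integral is therefore at most
\[
-\frac{1-y_j}{\alpha}+2y_j(1-y_j)+\frac43(1-\alpha)y_j^2,
\]
and this bound also holds when $y_j=1$. Put $\Sigma=\sum_jy_j^2\ge1/d$. Since $\sum_jy_j=1$,
\[
I(\xi)\le-\frac{d-1}\alpha+2(1-\Sigma)+\frac43(1-\alpha)\Sigma .
\]
The right-hand side decreases in $\Sigma$. Taking $\Sigma=1/d$ and using $d\ge2$, we bound it by
$-(d-1)(1-\alpha)/\alpha+\frac23(1-\alpha)\le-(1-\alpha)/3$.
\end{proof}

For a smooth function $w$ on $\RR^d$ put
\[
[w]=\max_{0\le j\le4}\ \sup_{k\in\RR^d}\,(1+|k|)^{\gamma+j}|D^jw(k)|.
\]

\begin{lemma}\label{weight}
There are an integer $n$, constants $R,c_0>0$ and a smooth, even, real function $w$ with $[w]<\infty$, such that $w(k)=\max\{|k|,R\}^{-\gamma}$ on $\ZZ^d$ and
\[
Mw(k)\le-c_0,\qquad k\in\ZZ^d\setminus\{0\}.
\]
\end{lemma}

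\begin{proof}
Let $v(k)=|k|^{-\gamma}$ for $k\neq0$, and $\xi=k/|k|$. Then
\[
Mv(k)=\sum_{j=1}^d\ \sum_{\ell=2^sr\in\Lambda}\frac{2^s}{|k|}\Big(\frac\ell{|k|}\Big)^{-1-2\alpha}H_j\Big(\xi,\frac\ell{|k|}\Big).
\]
This is a Riemann sum for $I(\xi)$. The range $z=\ell/|k|\notin[\delta,1/\delta]$ contributes $O(\delta^\gamma+\delta^{2\alpha})$ to the sum and to the integral, uniformly in $n$ and $k$. On $[\delta,1/\delta]$ the integrand is uniformly continuous in $(\xi,z)$, and the mesh is at most $1/(\delta n)$ provided $|k|\ge n/\delta$. Choose $\delta$ small, then $n$ large, and $R=n/\delta$. By Lemma~\ref{integral}, $Mv(k)\le-(1-\alpha)/4$ for $|k|\ge R$.

Define $w$ on $\ZZ^d$ as in the statement. If $|k|\ge R$, then $w(k)=v(k)$ and $w\le v$, so $Mw(k)\le Mv(k)$. If $0<|k|<R$, then $w$ attains its maximum at $k$. Some $k_i$ is nonzero and long jumps strictly decrease $w$, so $Mw(k)<0$. There are finitely many such $k$, and this gives $c_0$. Finally, $w$ differs from $v$ at finitely many lattice points, so it has a smooth even extension equal to $v$ outside a ball.
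\end{proof}

From now on $n$ is fixed as in Lemma~\ref{weight}. In the next section all constants depend only on $d$ and $\alpha$.

\section{Estimates on the corrector}\label{sec:corr}

Let $A_i=h_iD_i$. The function $h_i$ does not depend on $x_i$, so it commutes with $D_i$ and with all functions of $D_i$. Hence $A_i=D_ih_i$ is skew-symmetric and maps $L^2$ to $H^{-1}$, and $A_i^2=D_i^2h_i^2$ maps $L^2$ to $H^{-2}$.

We call an operator $S$ \emph{regular} if it is bounded from $H^{r-2}$ to $H^r$ for $r=0,1,2$. In that case
\[
\LL S=\frac12\sum_{j=1}^d\big(A_j^2S-2A_jSA_j+SA_j^2\big)
\]
is bounded on $L^2$. This is the operator that It\^o's formula produces when it is applied to $\langle u,Su\rangle$. Write $\delta_jS=[D_j,S]$. Expanding the commutators, one checks that
\begin{equation}\label{LS}
\LL S=\sum_{j=1}^d\Big(\frac12h_j^2\,\delta_j^2S+\eps\,h_j\big[g_j,(\delta_jS)D_j\big]+\frac{\eps^2}2\big[g_j,[g_j,SD_j^2]\big]\Big).
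\end{equation}

In Lemma~\ref{terms} and Theorem~\ref{corr}, $w$ is any smooth, even, real function with $[w]<\infty$. An \emph{index} is a triple $a=(i,l,l')$ with $l,l'\in\Lambda_i$. We associate with it
\[
m=l+l',\qquad L=\max\{|l|,|l'|\},\qquad
t_a(k)=-\tfrac12\,c_lc_{l'}\,k_i^2\,\nabla_l\nabla_{l'}w(k).
\]
There are $O(s^2)$ indices with $L\le2^s$, so $\sum_aL^{-\alpha}<\infty$. The sum of the $t_a$ with $m=0$ is $Mw$. Define
\[
O=\sum_{a:\,m\ne0}E_m\Op(t_a),\qquad
Z=\sum_{a:\,m\ne0}\frac2{|m|^2}E_m\Op(t_a),\qquad
G[w]=\Op(w)+\eps^2Z.
\]
If $w$ has compact support, \eqref{comm} and \eqref{LS} give
\begin{equation}\label{poisson}
\LL\,\Op(w)=\eps^2\Op(Mw)+\eps^2O,\qquad \frac12\sum_{j=1}^d\delta_j^2Z=-O.
\end{equation}
The oscillating part $O$ is as large as the averaged part and has no sign. The second identity is the Poisson equation by which the corrector $Z$ removes it.

We use two bounds on $t_a$. The increments $l,l'$ leave $k_i$ unchanged, and $|D^jw(k)|\le[w]\,|k_i|^{-\gamma-j}$. The mean value theorem then yields, for $k_i\ne0$,
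\begin{equation}\label{B1}
|t_a(k)|\le C[w]\,|k_i|^{2\alpha}\,\psi(l,|k_i|)\,\psi(l',|k_i|)\le C[w],
\end{equation}
while $t_a(k)=0$ for $k_i=0$. Next, write
\[
\nabla_l\nabla_{l'}w(k)=\int_0^1\!\!\int_0^1D^2w(k+sl+s'l')[l,l']\,ds\,ds'.
\]
Since $c_lc_{l'}|l||l'|\le L^\gamma$, we get
\begin{equation}\label{B2}
|D^jt_a(k)|\le C[w]\,L^\gamma|k|^{-\gamma-j},\qquad k\in\RR^d,\quad|k|\ge4L,\quad j=0,1,2.
\end{equation}

Let $V_{j,z}$ be the closed span of the functions $e^{\ii k\cdot x}$ with $k_j=z$. We shall use the following consequence of orthogonality. Suppose that, for some $j$ and $z_0$, an operator maps $V_{j,z}$ into $V_{j,z+z_0}$ for every $z\in\ZZ$. Then its norm is the supremum of the norms of its restrictions to these spaces.

\begin{lemma}\label{terms}
\begin{itemize}
\item[(i)] If $\mu_a$ are functions on $\ZZ^d$ with $|\mu_a|\le1$, then
\[
\Big\|\sum_aE_m\Op(\mu_at_a)\Big\|\le C[w].
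\]
In particular $O$ and $\Op(Mw)$ have norm at most $C[w]$.
\item[(ii)] Let $0\le r\le\gamma$. The term of index $a$ in $Z$ has norm at most $C[w]L^{-2\alpha}$ from $H^{r-\gamma}$ to $H^r$. Thus $Z$ is bounded between these spaces. It is symmetric and preserves real functions.
\item[(iii)] If $w$ has compact support, the series for $Z$ converges in norm from $H^{r-2}$ to $H^r$, for $r=0,1,2$. Thus $G[w]$ is regular.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $i$. The terms with first entry $i$ preserve each $V_{i,z}$, because $m_i=0$. By \eqref{B1} and \eqref{psi}, the sum of their norms on $V_{i,z}$ is at most $C[w]$.

(ii) We have to bound $|m|^{-2}(1+|k+m|)^r(1+|k|)^{\gamma-r}|t_a(k)|$. Recall that $|m|\ge cL$ by \eqref{gap}. Use \eqref{B2} when $|k|\ge4L$ and \eqref{B1} when $|k|<4L$. In both cases the bound is $C[w]L^{\gamma-2}=C[w]L^{-2\alpha}$. The last two claims follow from the identities
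\[
t_{(i,l,l')}(k-m)=t_{(i,-l,-l')}(k)=t_{(i,l,l')}(-k).
\]

(iii) Suppose $w$ vanishes for $|k|\ge N$. Then $t_a(k)=0$ unless $|k_i|\le N$ and $|k|\le N+2L$. The norm of the term of index $a$ is thus at most $C_wc_lc_{l'}(N+L)^2L^{-2}$, which is summable.
\end{proof}

The next result is the central estimate of the paper.

\begin{theorem}\label{corr}
If $w$ has compact support and $0<\eps\le1$, then
\[
\big\|\LL G[w]-\eps^2\Op(Mw)\big\|\le C\eps^3[w].
\]
The constant does not depend on the support of $w$.
\end{theorem}

\begin{proof}
\textbf{Step 1} (reduction). By \eqref{LS} and \eqref{poisson},
\[
\LL G[w]-\eps^2\Op(Mw)=\eps^2\sum_{j=1}^d\Big(\frac12(h_j^2-1)\,\delta_j^2Z+\eps\,h_jU_{j,1}+\frac{\eps^2}2U_{j,2}\Big),
\]
where $U_{j,r}$ is the $r$-fold commutator of $g_j$ with $(\delta_j^{2-r}Z)D_j^r$. By Lemma~\ref{terms}(i), $\|\delta_j^2Z\|\le C[w]$, and $\|h_j^2-1\|_\infty\le C\eps$. It remains to prove that $\|U_{j,r}\|\le C[w]$ for $r=1,2$.

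By \eqref{comm},
\[
(\delta_j^{2-r}Z)D_j^r=\sum_{a:\,m\ne0}E_m\Op(\mu_at_a),\qquad
\mu_a(k)=-\frac{2\,m_j^{2-r}k_j^r}{|m|^2}.
\]
We split $\mu_a=\mu_a'+\mu_a''$, where $\mu_a'=\mu_a1_{\{|k_j|<4L\}}$.

\textbf{Step 2} (the range $|k_j|<4L$). By \eqref{gap}, $|\mu_a'|\le C$. Lemma~\ref{terms}(i) shows that $\sum_aE_m\Op(\mu_a't_a)$ has norm at most $C[w]$. The same holds for its commutators with the bounded function $g_j$.

\textbf{Step 3} (the range $|k_j|\ge4L$). Fix $a$. The function $\mu_a''$ depends only on $k_j$, and the elements of $\Lambda_j$ have zero $j$-th coordinate. Hence the $r$-fold commutator of $g_j$ with $E_m\Op(\mu_a''t_a)$ is
\begin{equation}\label{high}
(-1)^r\sum_{q_1,\dots,q_r\in\Lambda_j}c_{q_1}\cdots c_{q_r}\,E_{m+q_1+\dots+q_r}\,
\Op\big(\mu_a''\,\nabla_{q_1}\cdots\nabla_{q_r}t_a\big).
\end{equation}
This operator maps $V_{j,z}$ into $V_{j,z+m_j}$, and vanishes on $V_{j,z}$ unless $|z|\ge4L$. In that case \eqref{B2} holds on the whole hyperplane $\{k_j=z\}$, where $|k|\ge|z|$. By the mean value theorem, on this hyperplane,
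\[
c_{q_1}\cdots c_{q_r}\,|\nabla_{q_1}\cdots\nabla_{q_r}t_a|\le C[w]\,L^\gamma|z|^{-\gamma}\prod_{s=1}^r\psi(q_s,|z|).
\]
Moreover $|\mu_a''|\le CL^{-r}|z|^r$. Using \eqref{psi}, we see that the norm of \eqref{high} on $V_{j,z}$ is at most
\[
C[w]\,L^{\gamma-r}|z|^{r(1-\alpha)-\gamma}\le C[w]\,L^{-r\alpha}.
\]
In the last inequality we used $r(1-\alpha)\le\gamma$ and $|z|\ge4L$. Thus \eqref{high} has norm at most $C[w]L^{-\alpha}$ on $L^2$. Summing over $a$ completes the proof.
\end{proof}

Now let $w$ be the weight of Lemma~\ref{weight}. Let $\chi$ be a smooth even cut-off, equal to one near the origin. Put
\[
w_N=w\,\chi(\cdot/N),\qquad G_N=G[w_N],\qquad G=G[w],\qquad Q(u)=\langle u,Gu\rangle.
\]

\begin{corollary}\label{lyap}
There are $\eps_0,c_1>0$ such that the following holds for $0<\eps\le\eps_0$ and $0\le\nu\le\eps$.
\begin{itemize}
\item[(i)] For $0\le r\le\gamma$, the operators $G_N:H^{r-\gamma}\to H^r$ are uniformly bounded and converge strongly to $G$. Moreover $C^{-1}\|u\|^2_{H^{-\gamma/2}}\le Q(u)\le C\|u\|^2_{H^{-\gamma/2}}$.
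\item[(ii)] Let $u\in L^2$ have zero mean, and assume $u\in H^1$ if $\nu>0$. Put
\[
B_N(u)=\langle u,(\LL G_N)u\rangle+2\nu\langle\Delta u,G_Nu\rangle .
\]
Then $|B_N(u)|\le C(\|u\|_2^2+\nu\|Du\|_2^2)$ and $\limsup_NB_N(u)\le-c_1\eps^2\|u\|_2^2$.
\end{itemize}
\end{corollary}

\begin{proof}
We have $\sup_N[w_N]<\infty$, and the symbols $t_a$ associated with $w_N$ converge pointwise to those associated with $w$. The first claim of (i) follows from Lemma~\ref{terms}(ii) by dominated convergence. The form of $\Op(w)$ is comparable to $\|u\|_{H^{-\gamma/2}}^2$, and that of $\eps^2Z$ is bounded by $C\eps^2\|u\|_{H^{-\gamma/2}}^2$. This gives the second claim for small $\eps$.

The functions $Mw_N$ converge to $Mw$ pointwise and boundedly. By Theorem~\ref{corr} and Lemma~\ref{weight}, the operators $\LL G_N$ are uniformly bounded and
\[
\limsup_N\,\langle u,(\LL G_N)u\rangle\le(-c_0\eps^2+C\eps^3)\|u\|_2^2.
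\]
For the viscous term, write
\[
2\langle\Delta u,G_Nu\rangle=-2\sum_j\langle D_ju,G_ND_ju\rangle+\sum_j\langle u,(\delta_j^2G_N)u\rangle.
\]
The first term on the right tends to $-2\sum_jQ(D_ju)\le0$. The second is bounded by $C\eps^2\|u\|_2^2$, by \eqref{poisson} and Lemma~\ref{terms}(i). Since $\nu\le\eps$, assertion (ii) holds with $c_1=c_0/2$ if $\eps_0$ is small.
\end{proof}

We decrease $\eps_0$, if necessary, so that $h_i\ge1/2$. The following hypothesis is in force in the rest of the paper.

\begin{hypothesis}\label{hy1}
$d\ge2$, $\alpha\in(0,1)$, $n$ is given by Lemma~\ref{weight}, and $0<\eps\le\eps_0$.
\end{hypothesis}

\section{Stochastic transport equation. Existence and uniqueness of weak solutions}\label{sec:lin}

Let $\gamma/2\le\rho<\gamma$ and $0\le\nu\le\eps$. Let $u_0\in L^2(\Omega,\mathcal F_0;H^{-\gamma/2})$, and let $f\in L^2(\Omega\times[0,T];H^{-\rho})$ be progressively measurable with zero spatial mean. We consider
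\begin{equation}\label{lin}
du+\sum_{i=1}^dA_iu\circ dW^i=(\nu\Delta u+f)\,dt.
\end{equation}
As usual for rough coefficients, the equation is defined through its It\^o form.

\begin{definition}\label{def}
A weak solution of \eqref{lin} is a process $u\in\HH$ such that, for every $\theta\in C^\infty(\TT^d)$ and a.e.\ $(\omega,t)$,
\begin{align*}
\langle u_t,\theta\rangle=\langle u_0,\theta\rangle
&+\int_0^t\Big(\langle f_s,\theta\rangle+\Big\langle u_s,\nu\Delta\theta+\frac12\sum_ih_i^2D_i^2\theta\Big\rangle\Big)ds\\
&+\sum_i\int_0^t\langle u_s,h_iD_i\theta\rangle\,dW^i_s.
\end{align*}
If $\nu>0$ we also require $u\in L^2(\Omega\times[0,T];H^1)$.
\end{definition}

The right-hand side defines a version of $u$ which is continuous in $H^{-2}$, and we always use this version. For $\nu=0$, no differentiability of $u$ and no energy inequality is assumed.

We recall the classical theory for $\nu>0$. For $u\in H^1$,
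\[
2\Big\langle\frac12\sum_iA_i^2u+\nu\Delta u,u\Big\rangle+\sum_i\|A_iu\|_2^2=-2\nu\|Du\|_2^2.
\]
Let $u_0\in L^2(\Omega,\mathcal F_0;L^2)$, $f_0\in\HH$, and let $b$ be bounded and progressively measurable. By \cite{KR}, equation \eqref{lin} with $f=f_0-\dv(bu)$ then has a unique solution in $L^2(\Omega;C([0,T];L^2)\cap L^2(0,T;H^1))$.

Suppose also that $f_0=0$ and $\dv\,b=0$. For $\Phi\in C^2(\RR)$ with bounded second derivative, It\^o's formula \cite{Kr} gives
\[
d\int\Phi(u)\,dx=-\nu\int\Phi''(u)|Du|^2dx\,dt.
\]
Taking $\Phi$ convex and approximating $|\cdot|^p$, we obtain
\begin{equation}\label{Lp}
t\mapsto\|u_t\|_p\ \text{ is almost surely nonincreasing},\qquad1\le p\le\infty.
\end{equation}

\begin{theorem}\label{apriori}
For every $\delta>0$ there is $\lambda\ge1$, depending only on $d,\alpha,\eps,\rho,\delta$, such that every weak solution of \eqref{lin} satisfies
\begin{equation}\label{est}
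\sup_{t\le T}e^{-\lambda t}\,\EE\|u_t\|^2_{H^{-\gamma/2}}+N_\lambda(u)^2
\le C_\eps\,\EE\|u_0\|^2_{H^{-\gamma/2}}+\delta\,\EE\int_0^Te^{-\lambda t}\|f_t\|_{H^{-\rho}}^2dt.
\end{equation}
If $f=0$ and $u_0$ has zero mean, then
\begin{equation}\label{est0}
\EE\int_0^T\|u_t\|_2^2\,dt\le C\eps^{-2}\,\EE\|u_0\|^2_{H^{-\gamma/2}}.
\end{equation}
The constants $C_\eps$ and $C$ do not depend on $\nu$, $T$ or $\delta$.
\end{theorem}

\begin{proof}
The spatial mean of $u$ is constant in time, and constants solve the homogeneous equation. We may therefore assume that the mean is zero.

\textbf{Step 1} (It\^o's formula). Let $\Pi$ be the projection on the modes $|k|\le J$. Then $\Pi u$ is a finite-dimensional It\^o process with square integrable coefficients. Apply It\^o's formula to $e^{-\lambda t}\langle\Pi u,G_N\Pi u\rangle$ and take expectations. The drift of the quadratic form is
\[
\Big\langle G_N\Pi u,\Pi\Big(\sum_iA_i^2u+2\nu\Delta u+2f\Big)\Big\rangle+\sum_i\langle\Pi A_iu,G_N\Pi A_iu\rangle.
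\]
Since $G_N$ is regular, this converges in $L^1(\Omega\times[0,T])$ to $B_N(u)+2\langle G_Nu,f\rangle$ as $J\to\infty$.

Next let $N\to\infty$, using Corollary~\ref{lyap}, dominated convergence and Fatou's lemma. For every $\lambda\ge0$ and a.e.\ $t$ we get
\begin{multline}\label{Qineq}
e^{-\lambda t}\,\EE Q(u_t)+\EE\int_0^te^{-\lambda s}\big(\lambda Q(u_s)+c_1\eps^2\|u_s\|_2^2\big)ds\\
\le\EE Q(u_0)+2\,\EE\int_0^te^{-\lambda s}\langle Gu_s,f_s\rangle\,ds.
\end{multline}
The form $Q$ is lower semicontinuous on $H^{-2}$, so \eqref{Qineq} holds for every $t$. With $\lambda=0$ and $f=0$ it gives \eqref{est0}.

\textbf{Step 2} (the forcing term). Corollary~\ref{lyap}(i) gives
$|\langle Gu,f\rangle|\le C\|u\|_{H^{\rho-\gamma}}\|f\|_{H^{-\rho}}$.
Since $\rho<\gamma$, for every $\eta>0$ we have
$\|u\|^2_{H^{\rho-\gamma}}\le\eta\|u\|_2^2+C_\eta Q(u)$.
Hence, given $\delta'>0$, for $\lambda$ large enough
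\[
2|\langle Gu,f\rangle|\le\delta'\|f\|^2_{H^{-\rho}}+\frac{c_1\eps^2}2\|u\|_2^2+\lambda Q(u).
\]
Insert this in \eqref{Qineq} and take $\delta'$ small. This proves \eqref{est}.
\end{proof}

\begin{theorem}\label{lip}
Let $F:\Omega\times[0,T]\times L^2\to H^{-\rho}$ be progressively measurable, with values of zero mean. Assume that $F(0)\in L^2(\Omega\times[0,T];H^{-\rho})$ and that, for a constant $L_F$,
\[
\|F(\omega,t,u)-F(\omega,t,v)\|_{H^{-\rho}}\le L_F\|u-v\|_2 .
\]
Then, for every $u_0\in H^{-\gamma/2}$, equation \eqref{lin} with $\nu=0$ and $f=F(u)$ has a unique weak solution. The same holds for vector-valued $u$.
\end{theorem}

\begin{proof}
\textbf{Step 1} ($F=f$ independent of $u$). Approximate $u_0$ and $f$ by their Fourier truncations, and take viscosities $\nu_j\downarrow0$. By \eqref{est}, the corresponding solutions are bounded in $\HH$. All the terms in Definition~\ref{def} are bounded linear functions of $u\in\HH$, so any weak limit point is a weak solution with $\nu=0$. It is unique by \eqref{est}.

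\textbf{Step 2} (general case). Given $v\in\HH$, let $\Gamma v$ be the solution with $f=F(v)$. By \eqref{est},
$N_\lambda(\Gamma v-\Gamma v')^2\le\delta L_F^2N_\lambda(v-v')^2$.
For small $\delta$ this is a contraction, and its fixed points are exactly the weak solutions. For vector-valued $u$, apply \eqref{est} to each component.
\end{proof}

We now turn to random drifts.

\begin{hypothesis}\label{hy2}
$\alpha<1/2$, and $q<\infty$ satisfies $d/q<1-2\alpha$.
\end{hypothesis}

Under this hypothesis we take $\rho=1+d/q$, which lies in $[\gamma/2,\gamma)$. The dual of the Sobolev embedding of $H^{d/q}$ gives, for vector fields $V$,
\begin{equation}\label{sob}
\|\dv\,V\|_{H^{-\rho}}\le C\|V\|_{q_*},\qquad\frac1{q_*}=\frac12+\frac1q.
\end{equation}

\begin{theorem}\label{random}
Assume Hypothesis~\ref{hy2}. Let $b$ be progressively measurable, with $\|b(\omega,t)\|_q$ bounded by a constant. For every $u_0\in H^{-\gamma/2}$, the equation
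\[
du+\dv(bu)\,dt+\sum_{i=1}^dh_iD_iu\circ dW^i=0
\]
has a unique weak solution. If $\dv\,b=0$ and $u_0\in L^p$, $1\le p\le\infty$, then $\|u_t\|_p\le\|u_0\|_p$ for a.e.\ $(\omega,t)$.
\end{theorem}

\begin{proof}
By \eqref{sob} and H\"older's inequality, Theorem~\ref{lip} applies to $F(u)=-\dv(bu)$.

For the last claim, mollify $b$ and $u_0$ in space, obtaining $b^j$ and $u_0^j$, and add viscosities $\nu_j\downarrow0$. The solutions $u^j$ satisfy $\|u^j_t\|_p\le\|u_0\|_p$ by \eqref{Lp}. Since $\|b^j\|_q\le\|b\|_q$, estimate \eqref{est} with $\delta$ small shows that $(u^j)$ is bounded in $\HH$. As $b^j\to b$ strongly in $L^2(\Omega\times[0,T]\times\TT^d)$, every weak limit point solves the equation with drift $b$, and so equals $u$. The $L^p$ bound defines a closed convex subset of $\HH$, and therefore passes to the weak limit.
\end{proof}

\begin{theorem}\label{diss}
Let $\alpha\in(0,1)$, $0\le\nu\le\eps$ and $f=0$. If $u_0\in L^2$ has zero mean, the solution of \eqref{lin} satisfies
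\[
\EE\|u_t\|_2^2\le\frac C{\eps^2t}\,e^{-c\eps^2t}\,\|u_0\|^2_{H^{-\gamma/2}},\qquad t>0,
\]
where $C,c>0$ depend only on $d$ and $\alpha$.
\end{theorem}

\begin{proof}
Let $\nu>0$. By \eqref{Lp} and \eqref{est0}, applied from time $s$,
\[
\EE\|u_{s+t}\|_2^2\le C(\eps^2t)^{-1}\,\EE\|u_s\|^2_{H^{-\gamma/2}}.
\]
In particular the mean energy is at least halved on each interval of length $2C\eps^{-2}$. Use the displayed bound on $[0,t/2]$ and this decay on $[t/2,t]$.

As $\nu\to0$, the solutions converge weakly in $\HH$ to the solution with $\nu=0$. By Definition~\ref{def}, they also converge weakly in $L^2(\Omega;L^2)$ at each fixed time. The bound passes to the limit.
\end{proof}

\section{Well-posedness of nonlinear transport equations}\label{sec:nl}

\begin{hypothesis}\label{hy3}
$K$ is a Fourier multiplier which maps real functions to real divergence-free vector fields and vanishes on constants. Its symbol is smooth away from the origin and homogeneous of degree $-\beta$, with $\beta\in[0,1]$. The exponents $\alpha$ and $p\in(1,\infty)$ satisfy
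\[
\alpha<\frac12,\qquad2\alpha+\frac dp<1+\beta.
\]
\end{hypothesis}

For the 2D Euler equations $\beta=1$, and the condition is $\alpha<\min\{1/2,\,1-1/p\}$. For SQG and IPM $\beta=0$, and the condition is $\alpha<1/2$ and $p>d/(1-2\alpha)$.

By an \emph{$L^p$-solution} of \eqref{SPDE} with $b=Ku$ we mean a weak solution $u\in\HH$ of \eqref{lin}, with $\nu=0$ and $f=-\dv(u\,Ku)$, such that $\|u_t\|_p$ is essentially bounded on $\Omega\times[0,T]$.

\begin{theorem}\label{main}
Assume Hypotheses~\ref{hy1} and~\ref{hy3}. For every $u_0\in L^p$ and $T>0$ there is a unique $L^p$-solution of \eqref{SPDE} with $b=Ku$. It is adapted to the filtration of $W$ and satisfies $\|u_t\|_p\le\|u_0\|_p$. If $u,u'$ are the solutions with data $u_0,u_0'$, then
\begin{equation}\label{stab}
\sup_{t\le T}\EE\|u_t-u'_t\|^2_{H^{-\gamma/2}}+\EE\int_0^T\|u_t-u_t'\|_2^2\,dt\le C\|u_0-u_0'\|^2_{H^{-\gamma/2}},
\end{equation}
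where $C$ depends on the data only through a bound on their $L^p$ norms.
\end{theorem}

\begin{proof}
\textbf{Step 1} (the nonlinear term). Choose $q$ with
\[
\max\{0,\ d/p-\beta\}<d/q<1-2\alpha,
\]
so that Hypothesis~\ref{hy2} holds. Define $r$ by $1/r=1/2+1/q-1/p$. Then $1/r>1/2-\beta/d\ge0$. By the Calder\'on--Zygmund and Sobolev inequalities, $K$ is bounded from $L^p$ to $L^q$ and from $L^2$ to $L^r$. Also $L^p\subset H^{-\gamma/2}$, because $d/p-d/2<1-2\alpha<\gamma/2$.

Let $u,u',v,v'\in L^2$, with $\|v\|_p\le R$ and $\|u'\|_p\le R$. Write
\[
u\,Kv-u'Kv'=(u-u')\,Kv+u'\,K(v-v').
\]
Since $1/p+1/r=1/q_*$, H\"older's inequality and \eqref{sob} give
\begin{equation}\label{nl}
\|\dv(u\,Kv-u'Kv')\|_{H^{-\rho}}\le CR\,\big(\|u-u'\|_2+\|v-v'\|_2\big).
\end{equation}

\textbf{Step 2} (existence). Let $R=\|u_0\|_p$ and
\[
\mathcal X=\{v\in\HH:\ \|v_t\|_p\le R\text{ for a.e. }(\omega,t)\}.
\]
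This is a nonempty closed subset of $\HH$. For $v\in\mathcal X$, the field $Kv$ is progressively measurable, divergence-free and bounded in $L^q$. Let $\Gamma v$ be the solution given by Theorem~\ref{random} with $b=Kv$. That theorem also shows that $\Gamma v\in\mathcal X$.

For $v,v'\in\mathcal X$, apply \eqref{est} to $\Gamma v-\Gamma v'$, whose initial value is zero. By \eqref{nl},
\[
N_\lambda(\Gamma v-\Gamma v')^2\le C\delta R^2\big(N_\lambda(\Gamma v-\Gamma v')^2+N_\lambda(v-v')^2\big).
\]
If $C\delta R^2\le1/4$, then $\Gamma$ is a contraction on $\mathcal X$. Its fixed point is an $L^p$-solution. The construction can be carried out in the filtration of $W$.

\textbf{Step 3} (uniqueness and stability). Let $u,u'$ be any two $L^p$-solutions, adapted to $(\mathcal F_t)$, and let $R$ bound their $L^p$ norms. Apply \eqref{est} to $u-u'$ and use \eqref{nl} with $v=u$ and $v'=u'$. For $\delta$ small the forcing term is absorbed by $N_\lambda(u-u')^2$. This gives \eqref{stab}, and in particular uniqueness.
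\end{proof}

\begin{remark}
The noise in \eqref{SPDE} may be multiplied by any constant $\kappa>0$, however small. A linear change of time restores $\kappa=1$ and multiplies the drift by $\kappa^{-2}$, which affects none of the hypotheses of Theorems~\ref{lip}, \ref{random} and~\ref{main}.
\end{remark}

\begin{remark}
Let $p\ge2$. Suppose that $u^\nu$ solves the nonlinear equation with viscosity $\nu$ and satisfies the usual bounds $\|u^\nu_t\|_p\le\|u_0\|_p$ and $2\nu\int_0^T\|Du^\nu\|_2^2\,dt\le\|u_0\|_2^2$. Since $\rho\ge1$, we can treat $\nu\Delta u^\nu$ as a forcing term in Step~3. This gives $\EE\int_0^T\|u^\nu-u\|_2^2\,dt\le C\nu$. Thus our solution of the Euler equations is the inviscid limit of the Navier--Stokes solutions with the same noise.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{Positive examples}

For $\eps=0$, the substitution $u(t,x)=v(t,x-W_t)$ turns every solution of a translation-invariant deterministic equation into an adapted solution of the stochastic one. We compare this case with $\eps>0$, taking $\alpha<1/2$.

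The IPM equation on $\TT^2$ has nonzero bounded solutions with zero initial datum \cite{CFG,IV}. The same is therefore true of \eqref{SPDE} with $\eps=0$. For every $\eps\in(0,\eps_0]$, Theorem~\ref{main} shows that bounded solutions are unique, for all bounded data.

Next, let $b_0$ be a bounded, periodic, divergence-free field for which the deterministic transport equation has more than one bounded solution, such as the field of N.~Depauw \cite{De}. Following \cite[Section 6.2]{FGP}, put $b(t,x)=b_0(t,x-W_t)$. Uniqueness fails for $\eps=0$. It holds for every $\eps\in(0,\eps_0]$, by Theorem~\ref{random}.

\subsection{A negative example: the characteristics}

The linear result of \cite{FGP} is proved by constructing a flow of diffeomorphisms. For our noise there is no flow of maps at all. Consider on $\RR^d$ the equation
\begin{equation}\label{SDE}
dX^i_t=h_i(X_t)\,dW^i_t,\quad i=1,\dots,d,\qquad X_0=x.
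\end{equation}
Its coefficients are continuous and uniformly elliptic. By \cite{SV}, it has a weak solution which is unique in law and Markov. Since $W$ is a functional of $X$, the law $P_x$ of the pair $(X,W)$ is also unique.

\begin{theorem}\label{nostrong}
Let $d\ge2$ and $\alpha\in(0,1)$, and assume Hypothesis~\ref{hy1}. For every $x\in\RR^d$ and $t>0$, the conditional law of $X_t$ given $W$ has almost surely no atoms. In particular, \eqref{SDE} has no strong solution on any interval $[0,t]$, and pathwise uniqueness fails.
\end{theorem}

\begin{proof}
For $k\in\ZZ^d\setminus\{0\}$ put $\theta(x)=e^{\ii k\cdot x}$ and
\[
m_t(x)=\EE_x\big|\EE_x[\theta(X_t)\,|\,W]\big|^2 .
\]

\textbf{Step 1} (average over the starting point). Let $h_i^N$ be the Fourier truncations of $h_i$. They are smooth and independent of $x_i$, and they converge uniformly to $h_i$. Let $\phi^N$ be the flow of \eqref{SDE} with these coefficients. The It\^o and Stratonovich forms of this equation coincide. By tightness and uniqueness in law, the law of $(\phi^N(x),W)$ converges to $P_x$.

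Fix $t$, and let $\check\phi^N$ be the flow driven by the Brownian motion $\check W_s=W_{t-s}-W_t$, $0\le s\le t$. By the theory of smooth flows \cite{Ku}, $(\check\phi^N_t)^{-1}=\phi^N_t$. Moreover $u^N_s=\theta\circ(\check\phi_s^N)^{-1}$ solves \eqref{lin} with $\nu=0$, $f=0$, coefficients $h_i^N$ and noise $\check W$.

Since $|u^N|=1$, weak limit points exist. They solve the equation with coefficients $h_i$, so they coincide with its unique solution $u$. As before, the convergence also holds weakly at time $t$. For every bounded continuous function $\Psi$ on $\TT^d\times C([0,t];\RR^d)$ we thus have
\[
\int_{\TT^d}\EE_x[\theta(X_t)\Psi(x,W)]\,dx
=\lim_N\EE\int_{\TT^d}\theta(\phi^N_t(x))\Psi(x,W)\,dx
=\EE\int_{\TT^d}u_t(x)\Psi(x,W)\,dx.
\]
Hence $\EE_x[\theta(X_t)\,|\,W]=u_t(x)$ for a.e.\ $x$. Theorem~\ref{diss}, applied to the real and imaginary parts, gives
\[
\int_{\TT^d}m_t(x)\,dx\le C(\eps^2t)^{-1}|k|^{-\gamma}.
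\]

\textbf{Step 2} (every starting point). The generator $\frac12\sum_iD_i(h_i^2D_i)$ is in divergence form. By Nash's estimate \cite{Na}, the law of $X_t$ on $\TT^d$ has a density bounded by a constant $C_t$. Indeed, this holds for the smooth approximations uniformly in $N$.

Conditioning on $(X_s)_{s\le t}$ as well as on $W$ can only increase the second moment of a conditional expectation. Given $(X_s)_{s\le t}$, the pair $(X_{t+\cdot},W_{t+\cdot}-W_t)$ has law $P_{X_t}$. Therefore, for every $x$,
\[
m_{2t}(x)\le\EE_x\,m_t(X_t)\le C_t\int_{\TT^d}m_t(y)\,dy\le C_{t,\eps}|k|^{-\gamma}.
\]

\textbf{Step 3} (conclusion). Let $X,X'$ be two solutions starting at $x$, with the same $W$ and conditionally independent given $W$, as in \cite{YW}. By Step~2,
\[
\EE\,e^{\ii k\cdot(X_t-X_t')}=m_t(x)\to0\qquad\text{as }|k|\to\infty .
\]
Average over $k\in\{-J,\dots,J\}^d$ and let $J\to\infty$. This gives $P(X_t-X'_t\in2\pi\ZZ^d)=0$. Since $P(X_t=X_t')$ is the expected sum of the squared masses of the atoms of the conditional law, there are no atoms.
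\end{proof}

\end{document}
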